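# The moduli space of self-dual Chern–Simons vortices is Euclidean, but the zeros are not coordinates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the space of all topological $N$-vortex solutions of the planar self-dual Chern–Simons–Higgs equations: for every $N$ it is a smooth manifold diffeomorphic to $\mathbb R^{2N}$. We also settle the uniqueness problem for these vortices, in the negative. A solution is not determined by its zeros, and exponentially many solutions can have the same zeros. Finally, we find the sharp asymptotic radius of a disc in which $N$ zeros always determine the solution. The results apply to a topological sector of the mass-deformed ABJM model.

## 1. Introduction

Up to gauge, a topological vortex of the self-dual Chern–Simons–Higgs model [12, 15] is a solution $u=\ln|\phi|^2$ of

$$\Delta u+e^u(1-e^u)=4\pi\mu\ \text{ in }\mathbb R^2,\qquad u\to0\ \text{ at infinity},\qquad \mu=\sum_{j=1}^N\delta_{p_j}.\tag{1}$$

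The $p_j$ are the zeros of the Higgs field $\phi$, repeated according to multiplicity.

Our starting point is the work of Han and Tarantello [10]. They found unexpected families of radial non-topological vortices in the sector $\chi_1=\phi_2=0$ of an Abelian truncation of the ABJM model. In the sector $\phi_1=\phi_2=0$ of the same truncation, the Bogomolny equations reduce to

$$\Delta u_1=e^{u_2}(e^{u_1}-1)+4\pi\mu_1,\qquad \Delta u_2=e^{u_1}(e^{u_2}-1)+4\pi\mu_2 .$$

If $\mu_1=\mu_2$, then $\Delta(u_1-u_2)=e^{u_1}-e^{u_2}$, so the topological solutions are exactly the solutions $u_1=u_2$ of (1). We study the full solution set in this case, without any symmetry assumption.

### Previous results

For the Abelian Higgs model, Taubes [19] proved that the zeros can be prescribed freely and determine the vortex. The moduli space is therefore $\mathbb C^N$. For (1) the nonlinearity is not monotone, and the corresponding problem has remained open.

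- Solutions exist for every $\mu$ (Wang [20], Spruck–Yang [16]).
- The radial solution is unique (Chen–Hastings–McLeod–Yang [3]).
- Choe [4] proved uniqueness and nondegeneracy when the distances between distinct zeros are all at least $C(N)$, or all at most $1/C(N)$.
- On a torus, Choe [4] and Tarantello [18] proved uniqueness of solutions of topological type at small coupling. Solutions of other types exist there [17]. Huang and Lin [13] asked whether the coupling threshold depends only on $N$, and tied this question to planar uniqueness.
- Index computations give $2N$ as the number of parameters [14, 5]. See [9] for a vanishing theorem in the model with a Yang–Mills term.

Parts of the physics literature take uniqueness for granted and use the zeros as global coordinates, for example [6]. I know of no earlier proof that the solution space of (1) is a manifold, or even that it is connected.

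### New results

Identify $\mu$ with $P(z)=\prod(z-p_j)$, and let $\mathcal P_N\cong\mathbb C^N$ be the space of monic polynomials of degree $N$. The moduli space and its zero map are

$$\mathcal M_N=\{(P,v)\in\mathcal P_N\times H^2(\mathbb R^2):\ u=-\ln(1+|P|^{-2})-v\text{ solves (1)}\},\qquad \Pi(P,v)=P .$$

Solutions decay exponentially, so all of them occur in $\mathcal M_N$.

**Theorem A.** *Let $N\ge1$. At every point of $\mathcal M_N$, the linearization of (1) in $(P,v)$ is onto $L^2$ and has kernel of dimension $2N$. The manifold $\mathcal M_N$ is diffeomorphic to $\mathbb R^{2N}$, and $\Pi$ is properly homotopic to a diffeomorphism. In particular, for almost every $P$ the number of solutions is finite and odd.*

**Theorem B.**

1. *If $N\ge2$ zeros lie in a disc of radius $N/6$ and have mutual distances at least $12$, then (1) has at least two solutions. An example is the $50\times50$ square grid of spacing $12$.*
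2. *On a nonempty open subset of $\mathcal P_N$ there are at least $2^{\lfloor N/2500\rfloor}$ solutions.*
3. *For large $n$, two zeros of multiplicity $n$ at distance $5n$ admit at least two solutions.*

Let $R_N$ be the supremum of the radii $R$ such that (1) has a unique solution whenever its $N$ zeros lie in the disc $B_R$. Let $\sigma_*$ be the supremum of the number of zeros per unit area over all doubly periodic solutions of the differential equation in (1). These are the vortex condensates of Caffarelli–Yang [2].

**Theorem C.** $\displaystyle\lim_{N\to\infty}R_N/\sqrt N=(\pi\sigma_*)^{-1/2}$, *and this number lies in $[4,6]$.*

**Corollary D.** *Let $N\ge2500$. No choice of a solution of (1) depends continuously on $P\in\mathcal P_N$. On a torus, the coupling threshold for uniqueness of solutions of topological type cannot be chosen independently of the zeros.*

The main new idea is the identity (9) in Section 3. It comes from the linearized stress tensor and replaces monotonicity of the nonlinearity by log-concavity. Theorem B was suggested by the wall picture of large vortices [1] and by non-uniqueness for Bernoulli-type free boundary problems [11, 8]. The number $2500$ is not optimized.

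## 2. Estimates and barriers

Put $w=-u$. We embed (1) in the family

$$-\Delta w+f_s(w)=4\pi\mu,\qquad w\to0\text{ at infinity},\qquad 0<s\le1,\tag{2}$$

where

$$f_s(w)=(1-\rho)\theta,\qquad \rho=e^{-w},\qquad \theta=\frac{\rho}{s+(1-s)\rho}.$$

Equation (1) is the case $s=1$, and $s\to0$ gives the Abelian Higgs equation. We have $f_s'=\theta(\rho+\theta-1)$. For $w>0$ the following properties hold.

- **(F1)** $f_1\le f_s\le\min(w,1)$, $\ |f_s'|\le\min(1,\rho/s)$, and $f_s'<1$.
- **(F2)** $f_s'\ge1/2$ for $w\le1/10$.
- **(F3)** $f_s'/f_s=\theta/(1-\rho)-1$ is strictly decreasing in $w$.
- **(F4)** $f_s'(w)\to e^{-w}$ as $s\to0$, uniformly for bounded $w$.

We often omit $s$. Let $Z$ be the set of zeros, let $d(x)=\operatorname{dist}(x,Z)$, and put

$$L=-\Delta+f'(w):H^2\to L^2 .$$

This operator is self-adjoint and Fredholm, because $f'(w)\to1$ at infinity.

Let $\Gamma>0$ be the fundamental solution of $-\Delta+1$, and put $K_\mu=4\pi\Gamma*\mu$. Note that $e^{-4\pi\Gamma(x)}\le\min(1,C|x|^2)$.

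**Lemma 1.** *Every solution of (2) satisfies*

$$K_\mu\le w\le K_\mu+CN^3,\qquad w\le CN^3/d,\tag{3}$$

*with an absolute constant $C$. Moreover, with $e_\mu=\sum_je^{-|x-p_j|/2}$,*

$$w\le C_Ne_\mu\ \text{ on }\{d\ge1\},\qquad |h|\le C_N\|h\|_\infty e_\mu\ \text{ for }h\in\ker L.\tag{4}$$

*Proof.* The maximum principle gives $w\ge0$, and then $y=w-K_\mu\ge0$ by (F1). By (F2), each solution decays exponentially with its derivatives. Hence $\int f(w)=4\pi N$.

Integrating $\Delta\rho=|\nabla\rho|^2/\rho-\rho f(w)$ gives $\int|\nabla\rho|^2/\rho\le4\pi N$. Therefore

$$\int|\nabla(1-\rho)^2|\le\int\rho(1-\rho)^2+\int|\nabla\rho|^2/\rho\le8\pi N .$$

The Sobolev inequality $\|g\|_2\le C\|\nabla g\|_1$ now yields $|\{w>1\}|\le CN^2$.

On $\{w\le1\}$ we have $w\le Cf(w)$, so $\|\min(y,1)\|_2\le CN$. Also $\|\Delta y\|_2=\|f(w)-K_\mu\|_2\le CN$. Applying the Faber–Krahn inequality to $(y-1)_+$, we obtain

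$$\|y\|_2\le CN+CN\|\nabla y\|_2\le CN+CN^{3/2}\|y\|_2^{1/2}.$$

Thus $\|y\|_{H^2}\le CN^3$, which proves the first part of (3). The second part follows from the mean value inequality, since $w$ is subharmonic off $Z$.

Finally, $w\le1/10$ where $d\ge C_N$, and $\Delta e_\mu\le e_\mu/4$. So (4) follows from (F2) by comparison. ∎

**Compactness.** Take a sequence of solutions with $N$ zeros and $s$ bounded away from $0$, and translate them arbitrarily. By (3) and elliptic estimates, $w-K_\mu$ converges in $C^1_{\rm loc}$ along a subsequence. The limit solves (2), and its divisor consists of the limits of the zeros that stay bounded.

We next set up monotone iteration, as in [16, 2]. A *supersolution* is a uniformly locally integrable $\overline w\ge0$ with $-\Delta\overline w+f(\overline w)\ge4\pi\mu$ in distributions. A *subsolution* is a compactly supported $\underline w$ with $0\le\underline w\le K_\mu+C$ that satisfies the opposite inequality.

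We use two building blocks. For $W(t)=\ln(1+e^t)$,

$$-\Delta W(H)+f_1(W(H))=W'(H)\Big(\frac{1-|\nabla H|^2}{1+e^H}-\Delta H\Big).\tag{5}$$

With $r=|x|$, put $\zeta_a=2\ln(a/r)+\frac12(r^4/a^4-1)$ for $r<a$, and $\zeta_a=0$ otherwise. Then

$$\zeta_a\ge0,\qquad-\Delta\zeta_a=4\pi\delta_0-8r^2a^{-4}\mathbf 1_{B_a}.$$

Fix $\chi\in C_c^\infty$ with $|\nabla\chi|\le\frac12$, $\chi=(1-r^2)/8$ in $B_1$, and $\chi\le0$ elsewhere. For large $\Lambda$,

$$S_\Lambda=W\big(\Lambda\chi(x/\Lambda)\big)+\sum_j\zeta_{\Lambda/4}(x-p_j)\tag{6}$$

is a supersolution for every $s$. Outside $B_{\Lambda/2}$ this follows from (5). Inside,

$$-\Delta S_\Lambda-4\pi\mu\ge\frac1{4\Lambda}-e^{-3\Lambda/32}-\frac{128N}{\Lambda^2}\ge0 .$$

The function $S_\Lambda$ equals $\ln2$ outside a disc. It lies above any given subsolution once $\Lambda$ is large.

**Lemma 2.** *Between a subsolution and a larger supersolution there is a solution of (2). In particular, every subsolution lies below a solution. There is a smallest solution. If a solution $w$ lies above a subsolution $\underline w$, then $w-\underline w$ has a positive lower bound on each compact set.*

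*Proof.* The function $g(t)=t-f(t)$ is strictly increasing, so $Tw=K_\mu+\Gamma*g(w)$ preserves order. Also $T\underline w\ge\underline w$ and $T\overline w\le\overline w$. The iterates $T^k\underline w$ therefore increase, and they stay below both $\overline w$ and some $S_\Lambda$.

Their limit solves the differential equation. Near infinity it satisfies $w\le\ln2$, hence $\Delta w\ge w/3$, so it decays. Starting from $0$ gives the smallest solution. The last assertion follows from $w-\underline w\ge\Gamma*(g(w)-g(\underline w))$. ∎

The same iteration produces a periodic solution from a periodic supersolution.

## 3. A vanishing theorem

Let $w$ solve (2) with $N\ge1$. For real $h\in\ker L$ and a complex polynomial $Q$ of degree less than $N$, define

$$I_Q(h)=\operatorname{Re}\int_{\mathbb R^2}\frac QP\,f'(w)\,h .$$

The integrand is bounded, since $|f'(w)|\le C|P|^2$, and it decays exponentially.

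**Proposition 3.** *If $I_Q(h)=0$ for all such $Q$, then $h=0$.*

*Proof.* Write $D=\partial_1-i\partial_2$ and $\bar D=\partial_1+i\partial_2$, so that $D\bar D=\Delta$. The functions $f$ and $f'$ are evaluated at $w$.

**Step 1: behaviour at the zeros.** Place a zero of multiplicity $n$ at the origin. By analytic elliptic regularity, $h$ is real analytic and $\rho$ is $|z|^{2n}$ times a positive analytic function. Since $\Delta h=f'h$, every mixed term of the series $h=\sum h_{jk}z^j\bar z^k$ has $j,k\ge n+1$.

For $1\le m\le n$, take $Q=P/z^m$ and $Q=iP/z^m$. Green's formula outside a shrinking disc gives

$$0=\int z^{-m}\Delta h=-4\pi m\,h_{m0}.$$

Since $h$ is real, also $h_{0m}=0$. Hence

$$\bar Dh=\bar z^{\,n}\cdot(\text{an analytic function}).\tag{7}$$

**Step 2: a stress potential.** We have $\bar Dw=-2n/\bar z$ plus a smooth function. By (7), the product $\bar Dw\,\bar Dh$ is smooth on the whole plane. The equations for $w$ and $h$ give

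$$D(\bar Dw\,\bar Dh)=f\,\bar Dh+f'h\,\bar Dw=\bar D(fh).$$

The plane is simply connected, so there is a smooth complex function $\Theta$ with

$$\bar D\Theta=\bar Dw\,\bar Dh,\qquad D\Theta=fh .$$

Its gradient decays exponentially, so $\Theta$ is bounded.

**Step 3: the identity.** Put $F(w)=\int_0^wf$ and $G(w)=\int_w^\infty f$. By (F3),

$$f(w)=\int_0^w\frac{f'}{f}\,f>\frac{f'(w)}{f(w)}F(w),\qquad -f(w)=\int_w^\infty\frac{f'}{f}\,f<\frac{f'(w)}{f(w)}G(w).$$

Thus $\alpha=f-Ff'/f$ and $\beta=f+Gf'/f$ are both positive. Off $Z$, define

$$\eta=\frac{\bar Dh}{f},\qquad E=h-\eta\,Dw,\qquad A=\Theta-F\eta,\qquad B=\Theta+G\eta .$$

Then $D\eta=(f'/f)E$, and direct differentiation gives

$$\bar DA=-F\,\bar D\eta,\qquad \bar DB=G\,\bar D\eta,\qquad DA=\alpha E,\qquad DB=\beta E.\tag{8}$$

Since $2i\,dA\wedge d\overline B=(DA\,\overline{DB}-\bar DA\,\overline{\bar DB})\,dx$, we obtain

$$\big(\alpha\beta|E|^2+FG|\bar D\eta|^2\big)\,dx=2i\,d\big(A\,d\overline B\big).\tag{9}$$

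**Step 4: boundary terms.** Integrate (9) over a large disc with small discs around the zeros removed.

Near a zero of multiplicity $n$, (7) shows that $z^n\eta$ is analytic. Hence $A=O(|z|^{-n})$ and $\bar D\eta=O(|z|^{-n})$. Since $G=O(|z|^{2n})$, (8) gives $\bar DB=O(|z|^n)$. The quotient $G/f$ is an analytic function of $\rho$ near $\rho=0$, so

$$DB=fh+(G/f)f'h+D(G/f)\,\bar Dh=O(|z|^n).$$

Thus $A\,d\overline B$ is bounded, and the integrals over the small circles tend to zero.

Near infinity, $w$ is a positive solution of $\Delta w=(f/w)w$, and $f/w\to1$. Harnack's inequality and the gradient estimate give $|\nabla w|\le Cw$. The quantity $M=|h|+|\nabla h|+|\nabla^2h|$ decays exponentially, and

$$|d\Theta|+|F\eta|\le CwM,\qquad |B|\le C(1+M/w),\qquad |dB|\le CM/w .$$

On the large circle we therefore have

$$\oint A\,d\overline B=-\oint\overline B\,d\Theta-\oint F\eta\,d\overline B\longrightarrow0 .$$

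It follows that $E=0$ and $\bar D\eta=0$ off $Z$. Then $D\eta=0$ as well, so $\eta$ is constant and $h=\eta\,Dw$. But $Dw$ is unbounded at the zeros and $h$ is bounded. Hence $\eta=0$ and $h=0$. ∎

## 4. Proof of Theorem A

Fix $N$. Put $\lambda_P=\ln(1+|P|^2)$ and $w=v+\lambda_P-\ln|P|^2$. Equation (2) becomes

$$\mathcal F(s,P,v):=-\Delta v-\Delta\lambda_P+f_s(w)=0 .$$

The map $\mathcal F:(0,1]\times\mathcal P_N\times H^2\to L^2$ is smooth. Indeed, $1-\rho=1-e^{-v}+e^{-v}/(1+|P|^2)$ depends smoothly on $(P,v)$ in the algebra $H^2$, and $\theta$ depends smoothly on $(s,P,v)$ in $L^\infty$. Let $\mathcal M^s$ be the zero set for fixed $s$.

### Smoothness

The derivative of $\mathcal F$ in the direction $(\dot s,Q,\dot v)$ is

$$L(\dot v+\dot\lambda)-2f'(w)\operatorname{Re}(Q/P)+\dot s\,\partial_sf_s(w),$$

where $\dot\lambda$ is smooth and bounded, with bounded derivatives. Its pairing with $h\in\ker L$ is

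$$-2I_Q(h)+\dot s\int h\,\partial_sf_s(w).\tag{10}$$

The derivative in $(P,v)$ is Fredholm of index $2N$. By (10) and Proposition 3, it is onto. So each $\mathcal M^s$ is a $2N$-dimensional manifold, and $s$ is a submersion on $\mathcal F^{-1}(0)$.

### Small $s$

**Lemma 4.** *For some $s_0\in(0,1)$, the map $\Pi:\mathcal M^{s_0}\to\mathcal P_N$ is a diffeomorphism.*

*Proof.* The map is onto by Lemma 2. It suffices to show that, for small $s$, solutions are unique and $\ker L=0$.

Suppose this fails along a sequence $s_k\to0$. Let $h_k$ be a nonzero kernel element, or the difference of two solutions with the same zeros. After translating and normalizing, $h_k(0)=\|h_k\|_\infty=1$. We have $\Delta h_k=c_kh_k$, where $c_k$ is a derivative or a difference quotient of $f_{s_k}$, so $|c_k|\le1$.

Along a subsequence, the zeros converge in $\mathbb C\cup\{\infty\}$, $h_k\to h$ in $C^1_{\rm loc}$, and $c_k\to c$ weakly-$*$. By (3) and (F4), $c>0$ almost everywhere. But $\Delta h=ch$ and $h$ has a positive maximum at $0$. This contradicts the strong maximum principle. ∎

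Let $\mathcal W=\mathcal F^{-1}(0)\cap\{s_0\le s\le1\}$. The map $\Pi:\mathcal W\to\mathcal P_N$ is proper. Indeed, if $P_k\to P$, then compactness and (4) give a subsequence along which $v_k$ converges in $L^2$. The equation then gives convergence in $H^2$.

### A uniform estimate

To transport $\mathcal M^{s_0}$ to $\mathcal M^1$, we must keep the zeros from escaping to infinity. Fix a norm on polynomials of degree at most $N$. By compactness of the unit spheres, $\|UV\|$ is comparable to $\|U\|\,\|V\|$ when $\deg U+\deg V\le N$.

**Lemma 5.** *There is a constant $C$ such that, at every point of $\mathcal W$ and for all $h\in\ker L$,*

$$\|h\|_\infty\le C\max_{\|Q\|\le\|P\|}I_Q(h).$$

*Proof.* Otherwise there is a sequence with $h_k(x_k)=\|h_k\|_\infty=1$ along which the maximum tends to $0$. By (4), $x_k$ stays within a bounded distance of a zero.

Pass to a subsequence and factor $P_k=U_kV_k$ as follows: $U_k(x_k+\cdot)$ converges to a monic polynomial $U$ of degree $m\ge1$, and the roots of $V_k(x_k+\cdot)$ tend to infinity. The translates of $w_k$ converge to a solution with polynomial $U$. By (4), the translates of $h_k$ converge to an element $h$ of its kernel, with $h(0)=1$.

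Given $q$ of degree less than $m$, put $Q_k=q(\cdot-x_k)V_k$. Since $\|U_k\|$ is comparable to $(1+|x_k|)^m$, we have $\|Q_k\|\le C_q\|P_k\|$. Hence

$$I_{Q_k}(h_k)=\operatorname{Re}\int\frac{q(z)\,f_{s_k}'(w_k(x_k+z))}{U_k(x_k+z)}\,h_k(x_k+z)\longrightarrow0 .$$

By (F1) and (3), $|f_{s_k}'(w_k)|\le C\min(1,|U_k|^2)$. The fraction is therefore bounded by $C/(1+|z|)$, uniformly in $k$. By (4), the $h_k$ are bounded in $L^1\cap L^\infty$. So we may pass to the limit, and $I_q(h)=0$ for every $q$. This contradicts Proposition 3. ∎

### Conclusion

We have $|\partial_sf_s|\le1/s_0$. By (4), $|\int h\,\partial_sf_s(w)|\le C\|h\|_\infty$ for $h\in\ker L$. Lemma 5 and finite-dimensional duality therefore give $Q$ with $\|Q\|\le C\|P\|$ such that (10), with $\dot s=1$, vanishes for all $h\in\ker L$. The Fredholm alternative then supplies $\dot v$.

Thus every point of $\mathcal W$ has a tangent vector satisfying

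$$\dot s=1,\qquad\|\dot P\|<C'\|P\|.$$

These conditions are convex, and they can be met by a smooth vector field near each point. A partition of unity gives a smooth vector field satisfying them on all of $\mathcal W$.

By Gronwall's inequality and properness, its trajectories remain in compact sets in both time directions. Its flow is therefore a diffeomorphism $[s_0,1]\times\mathcal M^{s_0}\to\mathcal W$ that preserves $s$. Hence

$$\mathcal M_N=\mathcal M^1\cong\mathcal M^{s_0}\cong\mathbb R^{2N}.$$

The flow also gives the proper homotopy, so $\Pi$ has degree $\pm1$. The last assertion of Theorem A follows from Sard's theorem. ∎

## 5. Proof of Theorem B and Corollary D

From now on $s=1$.

**Separated vortices.** Suppose the zeros are simple, with mutual distances at least $2\sqrt{32}$. Then

$$\overline w=\ln2+\sum_j\zeta_{\sqrt{32}}(x-p_j)\tag{11}$$

is a supersolution. Indeed, for $a^2=32$ and $r<a$,

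$$f(\ln2+\zeta_a)\ge\tfrac14e^{-\zeta_a}\ge\frac{r^2}{4a^2}=\frac{8r^2}{a^4}.$$

**One large vortex.** Suppose $Z\subset\overline B_R$ and $3R\le\Lambda\le N/2$. Define

$$\underline w_\Lambda=-2\sum_j\ln\Big|\frac{\Lambda(z-p_j)}{\Lambda^2-\bar p_jz}\Big|+e^{r-\Lambda}-1\quad\text{in }B_\Lambda,\tag{12}$$

and extend it by $0$. With $t=r/\Lambda$, each modulus is at most $(t+\frac13)/(1+\frac t3)\le1-\frac12(1-t)$. The logarithmic term is thus at least $N(1-t)\ge2(\Lambda-r)$. Hence

$$\underline w_\Lambda\ge\Lambda-r.\tag{13}$$

In $B_\Lambda\setminus Z$ we get $\Delta\underline w_\Lambda\ge e^{r-\Lambda}\ge f(\underline w_\Lambda)$. Extension by zero adds a nonnegative measure to the Laplacian. So $\underline w_\Lambda$ is a subsolution.

**Part 1.** Centre the disc at the origin. The hypotheses force $N\ge36$. Lemma 2 gives one solution below (11) and one above $\underline w_{N/2}$. On the circle $|x-p_1|=6$, the first is at most $\ln2$ and the second is at least $N/3-6\ge6$. The $50\times50$ grid has circumradius $294\sqrt2<416<2500/6$.

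**Part 2.** Take $\lfloor N/2500\rfloor$ very distant copies of the grid, with spacing $12.01$. Put the remaining zeros far from these and from each other. Choose any subset of the copies.

Around each chosen copy, use the subsolution $\underline w_{1250}$ and a supersolution (6) above it. Around all other zeros, use $0$ and (11). Between the clusters the subsolutions vanish and the supersolutions equal $\ln2$, so they fit together.

Lemma 2 gives a solution for each subset, and these solutions are distinct by the comparison in Part 1. The construction is unaffected by small displacements of the zeros.

**Part 3.** Place the zeros at $\pm5n/2$. We construct a supersolution equal to $\ln2$ at the origin, and a subsolution whose value there tends to infinity with $n$. Lemma 2 then gives two solutions.

*The supersolution.* Let $k(r)=c-2\ln r-r^2/200$ on $(0,9/4]$, with $c$ chosen so that $k(9/4)=0$. Extend $k$ smoothly so that $k\le0$ for $r\ge9/4$, $k=0$ for $r\ge2.4$, and $|k'|\le0.99$ for $r\ge2.1$.

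Let $H=nk(|x-p|/n)$ within distance $2.4n$ of either zero $p$, and $H=0$ elsewhere. For large $n$, the bracket in (5) is nonnegative off $Z$. To check this, put $r=|x-p|/n$.

- For $r\le2.1$, we have $-\Delta H=1/(50n)$, whereas $|\nabla H|^2e^{-H}\le Ce^{-(n-1)k(2.1)}$.
- For $2.1\le r\le9/4$, both terms in the bracket are positive.
- Elsewhere $H\le0$, $|\nabla H|\le0.99$ and $\Delta H=O(1/n)$.

Thus $W(H)$ is the required supersolution.

*The subsolution.* On the closed unit disc, the map

$$\varphi(z)=3\int_0^z(1-t^2/2)^{-2}\,dt$$

has $\operatorname{Re}\varphi'>0$, so it is univalent. Moreover $\varphi(1/\sqrt2)=\sqrt2\,(1+\frac34\ln3)>5/2$. The Green potential

$$-2\ln\Big|\frac{z^2-1/2}{1-z^2/2}\Big|$$

has gradient of length $3/|1-z^2/2|^2=|\varphi'|$ on the unit circle.

Transport this potential by $\lambda\varphi$, where $\lambda<1$ and $\lambda\varphi(1/\sqrt2)=5/2$. We obtain a smooth domain $\Omega\ni0$ and a positive function $\psi_0$ on it with

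$$-\Delta\psi_0=4\pi(\delta_{5/2}+\delta_{-5/2}),\qquad \psi_0=0\ \text{ and }\ |\nabla\psi_0|=1/\lambda>1\ \text{ on }\partial\Omega .$$

Let $-\Delta\tau=1$ in $\Omega$ with $\tau=0$ on $\partial\Omega$, and put $\psi=\psi_0-\varepsilon\tau$. For small $\varepsilon>0$ we have $\psi>0$ in $\Omega$. Also $\gamma|\nabla\psi|^2\ge1$ on $\{\psi\le\delta\}$, for some $\gamma\in(0,1)$ and $\delta>0$.

Define $\Phi$ by $\Phi(0)=0$ and $\Phi'=(1-\gamma+\gamma(1-e^{-\Phi})^2)^{1/2}$. Then $\Phi''=\gamma f(\Phi)$, $\Phi'\ge\sqrt{1-\gamma}$, and $\Phi'\to1$ exponentially at infinity. Put $\underline w=\Phi(n\psi(x/n))$ in $n\Omega$ and $\underline w=0$ outside. It has the required logarithmic singularities, and in $n\Omega\setminus Z$

$$\Delta\underline w=\gamma|\nabla\psi|^2f(\underline w)+\varepsilon\Phi'/n\ge f(\underline w).$$

The inequality is immediate where $\psi\le\delta$. Elsewhere it holds for large $n$ because $f(\underline w)\le e^{-cn}$. So $\underline w$ is a subsolution, and $\underline w(0)\to\infty$. ∎

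*Proof of Corollary D.* A continuous section of $\Pi$ has closed image. By Theorem A and invariance of domain, the image is also open, so it is all of $\mathcal M_N$. Then $\Pi$ is injective, contrary to Theorem B.

By Sard's theorem, the open set in Theorem B(2) contains a regular value of $\Pi$. Over it there are at least three solutions, each with $L$ invertible. Huang and Lin [13, Corollary 1.1] proved that two such planar solutions yield two solutions of topological type of

$$\Delta u+\varepsilon^{-2}e^u(1-e^u)=4\pi\sum_j\delta_{\varepsilon p_j}$$

on a flat torus, for all small $\varepsilon$. ∎

## 6. Proof of Theorem C

Since $f\le1/4$, integration over a torus gives $\sigma_*\le1/(16\pi)$. The supersolution (11) on a triangular lattice gives $\sigma_*\ge1/(64\sqrt3)$. Hence $4\le(\pi\sigma_*)^{-1/2}<6$.

We show that at most one solution resembles a single large vortex. We then show that any other solution forces the density of the zeros to be asymptotically at most $\sigma_*$.

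### 6.1 Droplets

Fix $K>0$, put $R=K\sqrt N$, and suppose $Z\subset B_R$. Call a solution a *droplet* if $w\ge3R$ on $B_{3R}$.

**Proposition 6.** *For $N\ge N_0(K)$, each such configuration has at most one droplet.*

*Proof.* **Step 1: droplets are large.** In $B_{3R}$ a droplet satisfies $f(w)\le e^{r-3R}$. So $w-\underline w_{3R}$ is superharmonic there, and $w\ge\underline w_{3R}$. Now increase $\Lambda$ from $3R$ to $N/2$. The strict comparison in Lemma 2 preserves the inequality $w\ge\underline w_\Lambda$. By (13),

$$w\ge N/2-|x|.\tag{14}$$

Consequently, droplets form an open and closed subset of the solutions with $Z\subset B_R$.

**Step 2: $\ker L=0$ at a droplet.** First, the method of moving planes [7] gives

$$x\cdot\nabla w\le0\qquad\text{for }|x|>R.\tag{15}$$

To see that it applies, reflect $w$ in the line $x\cdot e=\lambda>R$, and call the result $w^\lambda$. In the half-plane $\{x\cdot e>\lambda\}$, the difference $w^\lambda-w$ has only positive singularities. It is a supersolution of a linear equation with bounded coefficient. By (F2), a negative minimum can occur only in the compact set $\{w\ge1/10\}$. The usual argument therefore moves the line from infinity to $\lambda=R$.

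We now construct $\xi>0$ with $L\xi>0$ from three pieces. Put $\ell=N/32$ and $U=w+\ln|P|^2$, so that $\nabla U=\frac{x}{2\pi|x|^2}*f(w)$. In $B_{8\ell}$ we have $\rho\le e^{-N/4}$ by (14). We also have $\rho\le Cd^2$ and $|\nabla w|\le CN(1+1/d)$. Hence, in $B_{8\ell}$, the functions $f$, $f'$, $wf'$ and $f'\nabla w$ are $O(e^{-N/10})$, even after multiplication by fixed powers of $N$.

*First piece.* Let $J=2\operatorname{Re}\sum_jp_j/(z-p_j)$. Let $\kappa$ be a standard cutoff, equal to $1$ on $B_\ell$ and supported in $B_{2\ell}$. Put

$$\xi_1=-x\cdot\nabla w-\kappa J=2N+(1-\kappa)J-x\cdot\nabla U .$$

In $B_{2\ell}$ we have $(1-\kappa)J=O(R)$. Since $\int f(w)=4\pi N$, we also have $|x\cdot\nabla U|\le2N/3+o(1)$ there. Together with (15), this gives $\xi_1\ge0$ everywhere.

Outside $B_{2\ell}$, differentiating the equation gives $L\xi_1=2f$. Inside, with $\mathcal A=B_{2\ell}\setminus B_\ell$,

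$$L\xi_1\ge-CRN^{-2}\mathbf 1_{\mathcal A}-O(e^{-N/10}).$$

*Second piece.* Put $\xi_2=w-\sum_j\zeta_{3\ell}(x-p_j)$. Outside $B_{4\ell}$ it equals $w$. Since $f'\ge-f$, we have there

$$L\xi_2=wf'-f\ge-(1+w)f .$$

In $B_{4\ell}$ we have $\Delta\xi_2\le e^{-N/4}$, and $\xi_2\ge N/4$ on the boundary. So $0\le\xi_2\le w$, and

$$L\xi_2\ge cN^{-1}\mathbf 1_{\mathcal A}-O(e^{-N/10})\quad\text{in }B_{4\ell}.$$

*Third piece.* Put $\xi_3=(1+N^{-8}|x|^2)^{-1}$. For $|x|\le N^4/2$ we have $L\xi_3\ge N^{-8}-f$. For $|x|\ge N^4/2$, (3) gives $w\le1/10$, and $L\xi_3>0$ by (F2).

Let $\varepsilon=N^{-1/4}$ and $\xi=\xi_1+\varepsilon\xi_2+\xi_3$. For large $N$, these estimates give $L\xi>0$ in $B_{4\ell}$ and for $|x|\ge N^4/2$. In the remaining region,

$$L\xi\ge N^{-8}+(1-\varepsilon-\varepsilon w)f>0 .$$

Indeed, the last term is negative only where $w\ge N^{1/4}/2$, and there it is at least $-we^{-w}$.

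If $h\in\ker L$, then $h/\xi\to0$ at infinity. If $t=\max(h/\xi)$ were positive, then $t\xi-h$ would be a nonnegative strict supersolution with a zero. The strong maximum principle excludes this. The same applies to $-h$, so $h=0$.

**Step 3: counting.** By Steps 1 and 2 and properness of $\Pi$, the droplets form a finite covering of the connected set of polynomials with roots in $B_R$. It suffices to count them over $P=z^N$.

There the Pohozaev identity gives $\int F(w)=2\pi N^2$ for every solution. Since $F$ is strictly increasing, every solution equals the smallest one. ∎

### 6.2 Flux density

**Lemma 7.** *Let $w_k$ be solutions with arbitrary divisors $\mu_k$, and let $r_k\to\infty$. Suppose that $w_k(x_k)=o(r_k^2)$ at some points $x_k=O(r_k)$. Then for every $\varphi\in C_c^\infty$,*

$$r_k^{-2}\int\varphi(x/r_k)\,\big(4\pi\,d\mu_k-f(w_k)\,dx\big)\to0 .$$

*Proof.* It suffices to show that $V_k(y)=r_k^{-2}w_k(r_ky)$ tends to $0$ in $L^1_{\rm loc}$. Since $\Delta V_k\le1/4$,

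$$\frac1{\pi r^2}\int_{B_r(y)}V_k\le V_k(y)+\frac{r^2}{32}.\tag{16}$$

By compactness for superharmonic functions, a subsequence converges in $L^1_{\rm loc}$ and almost everywhere to some $V\ge0$. The lower semicontinuous representative of $V$ also satisfies (16). Moreover $f(r_k^2V_k)\to0$ almost everywhere on $\{V>0\}$. Hence $\Delta V\le\frac14\mathbf 1_{\{V=0\}}$ as measures.

Let $y$ be a density point of $\{V=0\}$, and fix $\delta>0$. For small $r$, the disc $B_r(y)$ is covered by $C\delta^{-2}$ discs of radius $\delta r$ centred at zeros of $V$. By (16), $\int_{B_r(y)}V\le C\delta^2r^4$. Thus this integral is $o(r^4)$.

Testing against a mollifier at scale $r$ shows that the absolutely continuous part of $\Delta V$ vanishes almost everywhere on $\{V=0\}$. The singular part is nonpositive, so $\Delta V\le0$.

A nonnegative superharmonic function on the plane is constant. Applying (16) at $x_k/r_k$ shows that this constant is at most $r^2/32$ for every $r>0$. So $V=0$. ∎

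Let $b(\ell)$ be the supremum of the mean of $f(w)$ over a square of side $\ell$. The supremum runs over all such squares and all solutions, with any number of zeros. Put $b=\limsup_{\ell\to\infty}b(\ell)$.

**Lemma 8.** $b\le4\pi\sigma_*$.

*Proof.* Assume $b>0$, and fix $0<\varepsilon<b/2$. Call a square *good* for a solution $w$ if the mean of $f(w)$ on it is at least $b-\varepsilon$. A good square contains a point $x_0$ with $w(x_0)\le\ln(2/b)$.

By Lemma 7, every sufficiently large good square contains at least $(b-2\varepsilon)/4\pi$ zeros per unit area in its interior. Fix $\ell$ so large that this holds for all sides $\ge\ell$, and that $b(\ell)\le b+\varepsilon^2$.

Each good square of side $\ell$ lies in a disc of radius at most $3\ell$ on whose boundary $w<A$, where $A=A(\ell,b)$. To see this, note that the mean value inequality bounds $w$ in $L^1(B_{6\ell}(x_0))$. Testing the equation then bounds the number of zeros in $B_{5\ell}(x_0)$. So some circle about $x_0$, of radius in $[2\ell,3\ell]$, stays a definite distance from $Z$. Subharmonicity off $Z$ bounds $w$ on this circle.

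Now take a sequence of solutions and squares $Q=[0,\Lambda]^2$, with $\Lambda\to\infty$, along which the mean of $f(w)$ tends to $b$. They have two properties.

- Tile $Q$, up to a negligible margin, by squares of side $\ell$. The proportion that are not good is at most $\varepsilon+o(1)$, because $b(\ell)\le b+\varepsilon^2$.
- Divide $Q$ into a fixed number of equal squares. Each has mean at most $b+o(1)$, so each has mean $b+o(1)$ and eventually contains a zero. Thus $d=o(\Lambda)$ on $Q$, and $w\ge K_\mu\ge e^{-o(\Lambda)}$ there.

Choose a smooth $\mathbb Z^2$-periodic function $\omega\ge0$ with $|\nabla\omega|\le\frac12$, such that $\omega=0$ on $[\varepsilon,1-\varepsilon]^2$ and $\omega>0$ on $\partial[0,1]^2$. Put $Y=W(A-\Lambda\omega(x/\Lambda))$.

For large $\Lambda$, (5) shows that $Y$ is a supersolution for the empty divisor. It exceeds $A$ on $Q'=(\varepsilon\Lambda,(1-\varepsilon)\Lambda)^2$. On $\partial Q$ we have $Y\le e^{A-c\Lambda}<w$.

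Let $\mathcal U$ be the union of the open discs, attached to good tiles, whose closures lie in $Q'$. Define

$$\overline w=w\ \text{ on }\mathcal U,\qquad \overline w=\min(w,Y)\ \text{ on }Q\setminus\mathcal U .$$

The two definitions agree near $\partial\mathcal U$, and $\overline w=Y$ near $\partial Q$. A minimum of supersolutions is a supersolution. Hence $\overline w$ extends to a periodic supersolution for the periodic extension of $\mu|_{\mathcal U}$.

A periodic solution with these zeros therefore exists, and

$$\sigma_*\ge\mu(\mathcal U)/\Lambda^2\ge(1-6\varepsilon)(b-2\varepsilon)/4\pi .$$

Let $\varepsilon\to0$. ∎

### 6.3 Conclusion

Suppose $\pi K^2\sigma_*<1$, and suppose uniqueness fails in $B_{K\sqrt N}$ for infinitely many $N$. By Proposition 6, for large such $N$ there is a solution that is not a droplet. It is less than $3K\sqrt N=o(N)$ at some point of $B_{3K\sqrt N}$.

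Apply Lemma 7 at scale $\sqrt N$, with $\varphi\ge0$ equal to $1$ on $B_K$. Using Lemma 8, we get

$$4\pi=\lim\frac1N\int\varphi(x/\sqrt N)f(w)\le b\int\varphi\le4\pi\sigma_*\int\varphi .$$

This is impossible when $\int\varphi$ is close to $\pi K^2$. Hence $R_N\ge K\sqrt N$ for large $N$.

Suppose instead that $\pi K^2\sigma_*>1$. Choose a periodic solution $w_{\rm per}$ whose density of zeros exceeds $1/(\pi K^2)$. It is nonnegative by the maximum principle. For large $N$, we can select $N$ of its zeros, counted with multiplicity, in $B_{K\sqrt N}$.

For this configuration $w_{\rm per}$ is a supersolution, so there is a solution below it. By (13) there is also a solution above $N/2-|x|$. For large $N$ the two differ at any fixed regular point of $w_{\rm per}$. Hence $R_N\le K\sqrt N$ for large $N$, and Theorem C follows. ∎
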